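\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\N}{\mathbb N}
\newcommand{\HH}{\mathbb H}
\newcommand{\D}{\mathbb D}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\An}{\mathbb A}
\newcommand{\m}{\mathfrak m}
\newcommand{\M}{\mathsf M}
\newcommand{\Nc}{\mathcal N}
\newcommand{\ind}{\mathbf 1}
\newcommand{\pa}{\partial}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
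\DeclareMathOperator{\crad}{crad}
\DeclareMathOperator{\Ai}{Ai}

\title{The Airy Area Law for the SLE$_{8/3}$ Loop in Natural Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the area enclosed by an SLE$_{8/3}$ loop of unit natural length has, up to a constant factor, the law of the area under a Brownian excursion. This is the continuum form of the conjecture of Richard, Guttmann and Jensen on self-avoiding polygons. It determines the joint distribution of length and area under Werner's measure, and hence for outer boundaries of Brownian loops. The proof rests on a quadratic equation that relates one loop to two independent loops.
\end{abstract}

\section{Introduction}

For $0<\kappa<8$, the natural time of SLE$_\kappa$ is its Minkowski content in dimension $d=1+\kappa/8$ \cite{LR}. Its scaling behavior is now understood in detail: one knows the H\"older exponent and the modulus of continuity \cite{ZHolder,HY}, the exact Hausdorff measure \cite{OA,ZHaus}, and exponential integrability \cite{ZExp}. Zhan's uniform dimension theorem \cite{ZUnif} shows that the curve multiplies the dimension of every set of natural times by $d$. These results make precise that the curve travels a distance of order $t^{1/d}$ in time $t$. They do not identify the distribution of any quantity measured at a given natural time. In this paper we compute such a distribution.

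Throughout, $\kappa=8/3$ and $d=4/3$. The SLE$_{8/3}$ loop measure is Werner's conformally invariant measure on self-avoiding loops \cite{Werner,ZLoop}. It describes the outer boundaries of Brownian loops and of critical percolation clusters, and is the conjectured scaling limit of self-avoiding polygons. Write $L$ for the natural length of a loop and $A$ for the area it encloses. Let $n$ be the measure on counterclockwise loops rooted at $0$. By scaling, $n(L\in dt)=a_0t^{-3/2}dt$ for some $a_0>0$, and the conditional law of $A/L^{3/2}$ given $L=t$ does not depend on $t$.

Let $\mathcal B=\int_0^1\mathbf e(t)\,dt$, where $\mathbf e$ is a standard Brownian excursion. The law of $\mathcal B$ is called the \emph{Airy distribution}.

\begin{theorem}\label{thm:main}
There is a constant $\mathfrak a\in(0,\infty)$ such that, for every $t>0$, the area of the SLE$_{8/3}$ loop conditioned on $L=t$ has the law of $\mathfrak a\,t^{3/2}\mathcal B$.
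\end{theorem}

The constant $\mathfrak a$ only reflects the normalization of length. It cancels in ratios such as $\EE[A^2\mid L]/\EE[A\mid L]^2=10/(3\pi)$.

\begin{corollary}\label{cor:scaling}
For all $s,g>0$,
\[
 \int(1-e^{-sL-gA/\mathfrak a})\,dn
 =-\sqrt{2\pi}\,a_0\,(2g)^{1/3}\,
 \frac{\Ai'(2^{1/3}sg^{-2/3})}{\Ai(2^{1/3}sg^{-2/3})}.
\]
\end{corollary}

\begin{corollary}\label{cor:BM}
Let $L$ and $A$ be the natural length and enclosed area of the outer boundary of a planar Brownian bridge of duration one. Under the law of the bridge weighted by $L^{3/2}$, the ratio $A/L^{3/2}$ is distributed as $\mathfrak a\mathcal B$. In particular,
$\EE[L^{3/2}]\,\EE[A^2L^{-3/2}]=2\pi/15$.
\end{corollary}

Richard, Guttmann and Jensen \cite{RGJ} conjectured the scaling function in Corollary~\ref{cor:scaling} for self-avoiding polygons in 2001, and supported it by exact enumeration. Cardy \cite{Cardy} gave a field-theoretic argument, using branched polymers and dimensional reduction. Richard \cite{Richard} found the same law numerically for outer boundaries of random walk loops. The closest rigorous results we know are the mean area $\pi/5$ of the filled Brownian bridge, due to Garban and Trujillo Ferreras \cite{GT}, and the work of Beliaev and Johansson Viklund \cite{BV} on the second moment of the area of an SLE$_{8/3}$ bubble of given radius. Neither involves natural length. We are not aware of an earlier proof of Theorem~\ref{thm:main}. Our results concern the continuum loop; we do not address the convergence of lattice polygons.

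Theorem~\ref{thm:main} is a consequence of the following \emph{loop equation}.

\begin{theorem}\label{thm:loop}
There is $c>0$ such that, for every $f\in C_c^\infty((0,\infty)^2)$,
\begin{equation}\label{eq:loop}
 \iint\bigl[f(L_1+L_2,A_1+A_2)-f(L_1,A_1)-f(L_2,A_2)\bigr]\,dn\,dn
 =-\frac1{2\pi c}\int L\,\pa_Af\,dn.
\end{equation}
\end{theorem}

Here is the idea of the proof. A figure eight is a limit of pairs of disjoint loops, and also of single loops with a narrow neck. Translating one loop of a pair produces a flux of measure through the set of figure eights. So does translating one arc of a single loop. The two fluxes agree, up to a constant, when the two translations are perpendicular. Now mark two points $p,q$ according to natural length, and translate with velocity $1/\overline{(p-q)}$. For a pair of loops, this motion preserves length, area and the product measure. Its flux can therefore be computed as $|p-q|\to\infty$, where the loops are independent, and this gives the left side of \eqref{eq:loop}. For a single loop, the perpendicular motion changes the area at a constant rate, which gives the right side.

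We never construct the fluxes themselves. We prove instead the integration by parts formula that expresses their equality. For avoidance events it reduces to the holomorphicity of an explicit boundary observable. This step uses conformal restriction \cite{LSWres}, the boundary Ward identity of Friedrich and Werner \cite{FW}, and a Coulomb gas integral of the kind studied in \cite{Dub}. Brownian intersection exponents then allow us to pass from avoidance events to area and length.

Unless otherwise indicated, $C$ denotes a constant whose value may change, and constants implicit in $\lesssim$ may depend on the data fixed in the proof at hand. A factor $\delta^{-o(1)}$ means $C_\tau\delta^{-\tau}$ for every $\tau>0$. We write $\pa$ for the holomorphic Wirtinger derivative, $|S|$ for area, $S^\eps$ for the $\eps$-neighborhood of $S$, and $\An(y;r,R)=\{r<|z-y|<R\}$. We fix a smooth increasing function $\chi$ that equals $0$ on $(-\infty,1]$ and $1$ on $[2,\infty)$.

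The paper is organized as follows. Section~\ref{sec:prelim} collects estimates for the loop measure. Section~\ref{sec:obs} introduces the observable. Section~\ref{sec:slit} proves the integration by parts formula given an initial segment of the loop, and Section~\ref{sec:remove} removes that segment. Section~\ref{sec:proofs} proves the results stated above.

\section{Preliminaries}\label{sec:prelim}

\subsection{The loop measure and natural length}

Let $\mu$ be Werner's measure on oriented simple loops, each orientation carrying the mass of the unoriented loop. We use the following facts. The first is from \cite{Werner}; the others are from \cite[Section~4]{ZLoop}, except for the last moment bound, which is \cite[Remark~1.8]{ZHolder}.

\begin{enumerate}[label=(M\arabic*)]
\item A conformal map from an open set $V\subset\widehat\C$ onto $V'$ sends the restriction of $\mu$ to loops in $V$ to its restriction to loops in $V'$. Up to orientation and a constant, $\mu$ is the image of the Brownian loop measure under taking outer boundaries.

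\item Almost every loop $\ell$ has a finite Minkowski content measure $\m=\m_\ell$, which is conformally covariant with exponent $4/3$. We have $\mu(d\ell)\m_\ell(dp)=\mu_p(d\ell)\,d^2p$, where the rooted measures $\mu_p$ are M\"obius covariant with exponent $2/3$. For some $c_0\in(0,\infty)$, $\mu_0(\ell\not\subset B(0,r))=2c_0r^{-2/3}$. The measure $n$ is the counterclockwise half of $\mu_0$.

\item Under $\mu_0$, let $\sigma$ be the initial segment of logarithmic capacity $\rho$, when it exists. Given $\sigma$, the rest of the loop is chordal SLE$_{8/3}$ in $D=\widehat\C\setminus\sigma$ from the tip $a$ to $b=0$. Let $\psi:D\to\D$ be conformal with $\psi(\infty)=0$. The law of $\sigma$ has density $C\rho^{-2/3}|\psi(a)-\psi(b)|^{-2}$ with respect to stopped whole-plane SLE$_{8/3}(2)$. Under the latter law, the angle between $\psi(a)$ and $\psi(b)$ is a stationary radial Bessel process with density proportional to $\sin^3(\cdot/2)$.

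\item Under $\mu_p(d\ell)\m_\ell(dq)$, the loop is, given $q$, a M\"obius image of two-sided whole-plane SLE$_{8/3}$. In natural time the latter is a transient process $\eta$, self-similar of index $3/4$, with stationary increments. Its halves are whole-plane SLE$_{8/3}(2)$ curves, and $\diam\eta[0,1]$ has all moments.
\end{enumerate}

For simply connected $V\subset V'$ and almost every $p\in V$,
\begin{equation}\label{eq:crad}
 \tfrac12\mu_p(\ell\subset V',\ \ell\not\subset V)
 =c_0\bigl(\crad_V(p)^{-2/3}-\crad_{V'}(p)^{-2/3}\bigr).
\end{equation}
Indeed, map $(V,p)$ to $(\D,0)$. The image of $B(p,\eps)$ lies between discs of radii $\eps(1\pm C\eps)/\crad_V(p)$. By (M1) and (M2), the loops in $V$ that leave $B(p,\eps)$ have mass $2c_0(\eps^{-2/3}-\crad_V(p)^{-2/3})+O(\eps^{1/3})$. Subtract this from the same formula for $V'$.

\begin{lemma}\label{lem:moments}
Put $M_\eps(S)=\eps^{-2/3}|S\cap\ell^\eps|$ and $M_0=\m$. For $k\in\N$, $0\le\eps\le s$ and $K>0$,
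\begin{gather}
 \int_{\{\diam\ell\ge\eps\}}M_\eps(B(0,s))^k\,d\mu_0\lesssim_k s^{(4k-2)/3},
 \qquad \|\m(B(y,s))\|_{L^{k+1}(\mu)}\lesssim_k s^{4/3},\label{eq:mom}\\
 \mu_0\bigl(\ell\not\subset B(0,R),\ \m(B(0,R))\le K\bigr)\lesssim_{k,K}R^{-k},\qquad R\ge1.\label{eq:tail}
\end{gather}
\end{lemma}

\begin{proof}
For chordal SLE in $\HH$, the $k$th moment of $M_\eps$ on an interior disc of radius $t\ge\eps$ is $O(t^{4k/3})$; see \cite[Lemma~3.1]{ZUnif} and its proof. Stop the loop when it leaves $B(0,t/2)$, an event of mass $Ct^{-2/3}$. The Markov property in (M3), which also holds at this time, and Koebe distortion bound the $L^k(\mu_0)$ norm of $M_\eps(\An(0;t,2t))$ by $Ct^{4/3-2/(3k)}$ for $t\ge C\eps$. The disc $B(0,C\eps)$ satisfies the same bound trivially. Summing over dyadic $t$ proves the first estimate, and integrating over the root proves the second.

On the event in \eqref{eq:tail}, the initial segment of capacity $R/8$ has length at most $K$. The density in (M3) is in $L^{3/2}$, so H\"older's inequality and (M4) give \eqref{eq:tail}.
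\end{proof}

We next recover length from area functionals. Let $\Omega$ be the domain on the left of the loop. Fix a smooth radial probability density $j$ supported in $\D$, and put
\[
 u_\eps=\eps^{-2}j(\cdot/\eps)*\ind_\Omega,\qquad
 \m_\eps(dz)=\eps^{-2/3}u_\eps(z)(1-u_\eps(z))\,d^2z.
\]

\begin{lemma}\label{lem:LLN}
There is $c_1\in(0,\infty)$ such that $\m_\eps\to c_1\m$ weakly, in measure on every set of finite $\mu$-mass.
\end{lemma}

\begin{proof}
Consider $\eta$ first. Let $\Xi_k$ be the $\m_1$-mass of the points whose nearest point on $\eta$ lies in $\eta[k,k+1)$. This sequence is stationary, and its mean $c_1$ is positive and finite by (M4). Its ergodic average can be computed as $k\to-\infty$. By stationarity and transience, the probability that $\eta[k,k+1]$ comes within distance $2$ of $\eta[-t,\infty)$ tends to zero as $k\to-\infty$. The average is therefore a rotation invariant function of the germ of a whole-plane SLE$_{8/3}(2)$ at its starting point. It is thus measurable for the remote past of the radial Bessel process, which is trivial. So the average equals $c_1$, and scaling gives $\m_\eps\to c_1\m$ in probability on each time interval.

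On an arc where a M\"obius map is within relative $C^1$-distance $\tau$ of a similarity, replacing the map by the similarity changes $u_\eps$ by $O(\tau)$, and hence changes $\m_\eps$ by $O(\tau M_{2\eps})$. The conclusion therefore passes to M\"obius images of $\eta$. It passes to $\mu$ by (M4), since $\m_\eps\le M_\eps$ controls the neighborhoods of the marked points.
\end{proof}

\subsection{Crossing estimates}

A \emph{system} $X$ is one oriented loop, or two disjoint loops oriented as the boundary of an open set. In both cases $\Omega\subset\widehat\C$ is the open set on the left. We put $L=\m_X(\C)$ and $A=\int(\ind_\Omega-\ind_\Omega(\infty))$. We call $X$ \emph{$R$-regular} if $X\subset B(0,R)$ and some complementary component, whose boundary is all of $X$, contains a disc of radius $1/R$. Put
\[
 \xi_1=2/3,\qquad \xi_2=35/12,\qquad \xi_3=20/3 .
\]

\begin{lemma}\label{lem:arms}
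Let $0<\delta<1/2$ and $R\ge2$. Restrict $\mu$, or $\mu\otimes\mu$, to $R$-regular systems in which each loop meets a prescribed disc of radius at least $\delta$ and has diameter at least that radius. Take at most four disjoint annuli $\An(y_j;r_j,R_j)$ with $r_j\ge\delta$, numbers $k_j\in\{1,2,3\}$, and at most four discs $B_i$ of radii $s_i$. Let $E$ be the event that $X$ crosses the $j$th annulus at least $2k_j$ times for every $j$. Then
\begin{equation}\label{eq:arms}
 \int_E\prod_i\m(B_i)\lesssim R^C\delta^{-o(1)}\prod_is_i^{4/3}\prod_j(r_j/R_j)^{\xi_{k_j}} .
\end{equation}
Moreover, for each $\tau>0$, the variable
\[
 \Nc=1+\sup_{y\in\C,\ r\le1}r^\tau\,\#\{\text{crossings of }\An(y;r,2r)\}
\]
has all moments under $\mu$ restricted to loops in $B(0,R)$ of diameter at least $1/R$, with bounds polynomial in $R$.
\end{lemma}

\begin{proof}
Take a union bound over the disc in the definition of regularity, and send its center to $\infty$. This costs a power of $R$. The loops are now outer boundaries of Brownian loops with disjoint hulls in a bounded region. The restricted Brownian loop measure has mass polynomial in $\log(R/\delta)$. All moments of the number of Brownian crossings of an annulus are also polynomial in $\log(R/\delta)$, since between successive crossings the path would leave the region with probability $\gtrsim1/\log(R/\delta)$.

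If $X$ crosses an annulus $2k$ times, the interiors of the hulls have $k$ crossing components in a slightly smaller annulus. These interiors are Jordan domains, and each Brownian loop visits the whole boundary of its hull. It must therefore traverse each of its components in both directions. This gives $k$ mutually disjoint pairs of Brownian crossings. For $k=1$ it gives a pair that does not disconnect the two boundary circles.

Given the paths outside the crossings, the crossings are independent Brownian excursions with prescribed endpoints. The events just described have probability at most $(r_j/R_j)^{\xi_{k_j}}\delta^{-o(1)}$ for given pairs, because $\xi_1$ is the disconnection exponent of two paths, $\xi_2=\xi(2,2)$ and $\xi_3=\xi(2,2,2)$; see \cite{LSW2,LSWan}. Summing over the choices of pairs proves \eqref{eq:arms} without weights. H\"older's inequality and \eqref{eq:mom} insert the weights.

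The same argument bounds the crossing numbers of $X$ by Brownian crossing numbers. A union bound over grids of dyadic annuli, using high moments, gives the last assertion.
\end{proof}

The parameter $\tau$ will always be arbitrarily small. Let $Y$ be a subarc from $p$ to $q$ of a loop in $B(0,R)$, and take the branch of $\log\frac{z-p}{z-q}$ on $\widehat\C\setminus Y$ that vanishes at $\infty$. Covering each dyadic annulus around $p$ and $q$ by boundedly many small discs, and counting crossings, gives
\begin{equation}\label{eq:wind}
 \Bigl|\log\frac{z-p}{z-q}\Bigr|\lesssim R^C\Nc\,\bigl(1\wedge\dist(z,\{p,q\})\bigr)^{-2\tau}.
\end{equation}

\subsection{Deformations}

For a function $f$ of compact sets and a continuous $v:X\to\C$, put
\[
 D_vf=\frac d{du}\Big|_{u=0}f((\mathrm{id}+uv)X),\qquad
 \pa_vf=\tfrac12(D_vf-iD_{iv}f).
\]
We write $\pa_w^Y$ when only a subarc or component $Y$ of $X$ moves, with a velocity $w$ that is holomorphic near $Y$. On length and area functionals this operator is defined by
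\begin{equation}\label{eq:der}
 \pa_w^Y\m(\phi)=\int_Y\bigl(w\,\pa\phi+\tfrac23w'\phi\bigr)\,d\m,\qquad
 \pa_w^Y\int_\Omega\phi=\frac i2\int_Y\phi w\,d\bar z,
\end{equation}
and it is extended by the chain rule. Line integrals are defined by Stokes' formula. In particular, for an arc $Y$ from $p$ to $q$ and a compactly supported Lipschitz function $v$,
\begin{equation}\label{eq:stokes}
 \frac i2\int_Yv\,d\bar z=-\frac1{2\pi i}\int_{\C\setminus Y}\pa\Bigl(v\log\frac{z-p}{z-q}\Bigr)d^2z .
\end{equation}
This is additive in $Y$, depends only on $v$ near $Y$, and equals $\frac i2(\bar q-\bar p)$ if $v=1$ near $Y$. It is controlled by \eqref{eq:wind}.

\begin{lemma}\label{lem:mazur}
Let $g_k\to g$ pointwise, where the $g_k$ are uniformly bounded and uniformly Lipschitz for the Hausdorff distance. There are convex combinations $\tilde g_k$ of $g_k,g_{k+1},\dots$ such that, for $\mu$- and $\mu\otimes\mu$-almost every $X$ and every continuous $v$, the derivatives exist and $D_v\tilde g_k\to D_vg$.
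\end{lemma}

\begin{proof}
Let $v$ be a rational function with rational coefficients. Away from the poles its local flow preserves both measures, by (M1). Along this flow the functions are Lipschitz. Hence their derivatives exist almost everywhere, and $D_vg_k\to D_vg$ weak-$*$ in $L^\infty$. Mazur's lemma and a diagonal argument give almost everywhere convergence for all such $v$. Since $|X|=0$, these functions are dense in $C(X)$ by the Hartogs--Rosenthal theorem. The Lipschitz bound extends the conclusion to every continuous $v$.
\end{proof}

\section{A boundary observable}\label{sec:obs}

Let $\gamma$ be chordal SLE$_{8/3}$ in $\HH$ from $0$ to $\infty$, with Loewner maps $g_t$ and driving function $W_t$. Put
\[
 G(p)=\frac{(\Im p)^{4/3}}{|p|^2},\qquad
 N(x,p)=\frac{(\Im p)^{4/3}}{(x-p)^2(x-\bar p)^2},\qquad
 \varphi(u)=u^{-3/2}(u-p)^2(u-\bar p)^2,
\]
with the principal branch of the power. By \cite{LR,ZDec},
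\begin{equation}\label{eq:decomp}
 \PP(d\gamma)\m_\gamma(dp)=c_GG(p)\,\PP_p^*(d\gamma)\,d^2p,
\end{equation}
where $c_G>0$ and $\PP_p^*$ is two-sided radial SLE through $p$. Under $\PP_p^*$, the curve after its hitting time $t_p$ of $p$ is chordal SLE. For real $x$, the function $N$ is $(\crad/2)^{-2/3}$ times the square of the Poisson kernel $\Im p/|x-p|^2$.

Define
\begin{equation}\label{eq:TS}
 T(x,p)=\frac{G(p)\varphi''(x)}{6\varphi(x)},\qquad
 S(x,p)=\frac{G(p)}{6\pi i\,\varphi(x)}\int_{\bar p}^p\frac{\varphi(u)\,du}{(u-x)^3}
 =\frac{G(p)}{12\pi i\,\varphi(x)}\int_{\bar p}^p\frac{\varphi''(u)\,du}{u-x}.
\end{equation}
The path runs radially outward from $\bar p$, along a large circular arc through the positive axis, and radially inward to $p$. The two integrals agree because $\varphi$ has double zeros at the endpoints. Thus $S$ is holomorphic in $x\in\HH$ off the ray $\{tp:t\ge1\}$. Expanding $\varphi''/\varphi$ gives
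\begin{equation}\label{eq:ward}
 T=\Bigl[\frac5{8x^2}+\sum_{z\in\{p,\bar p\}}
 \Bigl(\frac1{3(x-z)^2}+\Bigl(\frac1{x-z}-\frac1x\Bigr)\pa_z\Bigr)\Bigr]G .
\end{equation}

For a simply connected domain $V$ with two marked boundary points, uniformized by $\Phi:V\to\HH$, put $G_V=|\Phi'|^{2/3}G\circ\Phi$ and $T_V(x,p)=\Phi'(x)^2|\Phi'(p)|^{2/3}T(\Phi(x),\Phi(p))$. Define $S_V$ and $N_V$ in the same way. We say that a function has a \emph{regular pole} if, for some smooth function $B$, it equals
\[
 \frac{B(p)}{(x-p)^2}+\frac{3\,\pa B(p)}{x-p}+O(1),\qquad x\to p.
\]

\begin{lemma}\label{lem:pole}
The functions $T_V$, $N_V$ and
\[
 2\pi i\,S_V(x,p)-T_V(x,p)\log(x-p)-\frac{5\,G_V(p)}{6(x-p)^2}
\]
are holomorphic in $x\in V\setminus\{p\}$ and have regular poles. Here the logarithm has the same cut as $S_V$.
\end{lemma}

\begin{proof}
First let $V=\HH$ and put $y=x-p$. The assertion for $N$ is immediate, and that for $T$ follows from \eqref{eq:ward}, with $B=G/3$. The last integral in \eqref{eq:TS} shows that the jumps of $2\pi iS$ and $T\log y$ cancel.

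Write $\varphi(u)=e(u)(u-p)^2$, so that $\pa G/G=\frac23e'(p)/e(p)$. Near $p$,
\[
 E:=\int_{\bar p}^p\frac{e(u)\,du}{u-x}=e(x)\log y+H(x,p),
\]
where $H$ is regular and $\pa_pH(x,p)=(e(p)-e(x))/(p-x)$. The first integral in \eqref{eq:TS} equals $E+2y\pa_xE+\frac12y^2\pa_x^2E$. After removing its logarithmic part $\frac12\varphi''(x)\log y$, it is $J_0+J_1y+O(y^2)$, where
\[
 J_0=H+\tfrac32e,\qquad J_1=3\pa_xH+\tfrac52e'=3\pa J_0-5e',
\]
all evaluated at $x=p$. Hence $2\pi iS-T\log y$ has leading coefficient $\tilde B=GJ_0/(3e)$ and residue
\[
 \frac G{3e}\Bigl(J_1-J_0\frac{e'}e\Bigr)=3\pa\tilde B-\tfrac52\pa G .
\]
This is the assertion, with $B=\tilde B-\frac56G$.

For general $V$, put $\beta=\Phi''(p)/\Phi'(p)$. Then $\Phi'(x)^2/(\Phi(x)-\Phi(p))^2=y^{-2}+\beta y^{-1}+O(1)$, and $3\pa|\Phi'|^{2/3}=\beta|\Phi'|^{2/3}$. So regular poles are preserved. The term $\frac56G/y^2$ and the change of logarithm contribute the additional singular part
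\[
 \frac{G_V\log\Phi'}{3y^2}+\frac{\pa G_V\log\Phi'+(\frac16+\frac56)\beta G_V}{y},
\]
which is again a regular pole.
\end{proof}

The boundary values of $S$ have different meanings on the two sides. The first will describe a separate loop through $p$, and the second the part of the curve after $p$.

\begin{lemma}\label{lem:values}
Let $\Omega$ be the left component of $\HH\setminus\gamma$. For almost every $p$,
\begin{align}
 S(x,p)&=-\frac{4i}{3\pi}\,\EE[N_\Omega(x,p);\,p\in\Omega],&&x<0,\label{eq:left}\\
 S(x,p)&=G(p)\,\EE_p^*\Bigl[\frac{5\,g_{t_p}'(x)^2}{8(g_{t_p}(x)-W_{t_p})^2}\Bigr],&&x>0.\label{eq:right}
\end{align}
\end{lemma}

\begin{proof}
Put $X_t=g_t(x)-W_t$, $Z_t=g_t(p)-W_t$, $\Upsilon_t=\Im Z_t/|g_t'(p)|$, and $S_t=g_t'(x)^2|g_t'(p)|^{2/3}S(X_t,Z_t)$. Define $N_t$ and $G_t$ similarly. By direct differentiation, $\prod_jz_j^{-e_j/2}\prod_{j<k}(z_j-z_k)^{e_je_k/3}$ is annihilated by
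\[
 \frac43\Bigl(\sum_j\pa_j\Bigr)^2+\sum_j\Bigl(\frac2{z_j}\pa_j-\frac{2h_j}{z_j^2}\Bigr),\qquad h_j=\frac{e_j(e_j-1)}6 .
\]
Including its prefactor, the first integrand in \eqref{eq:TS} has this form, with $(e_x,e_p,e_{\bar p},e_u)=(-3,2,2,3)$. The corresponding weights are $(2,\frac13,\frac13,1)$. The $u$-term of the operator is a total derivative, and the integrand vanishes to second order at the endpoints. By It\^o's formula, $S_t$ is a local martingale. Also, Beurling's estimate bounds the Poisson kernel by $C\Upsilon_t^{1/2}$, so $N_t\lesssim\Upsilon_t^{1/3}$ is bounded.

Let $x<0$, and integrate along $|u|=|p|$. On this arc $|u-p|,|u-\bar p|\le2|u-x|$. Hence
\[
 |S/N|\lesssim\arg p\cdot\min(|p/x|,|x/p|)^{3/2},
\]
and $S_t$ is a bounded martingale. If $p\notin\Omega$, then $\arg Z_t\to0$ and $S_t\to0$. If $p\in\Omega$, then $Z_t/X_t\to1$ and $N_t\to N_\Omega$. Finally, for $x=-1$ and $p\to-1$,
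\[
 \frac SN\longrightarrow\frac{-i}{6\pi i}\int_{e^{-i\pi}}^{e^{i\pi}}(u+1)u^{-3/2}du=-\frac{4i}{3\pi}.
\]
This proves \eqref{eq:left}.

Let $x>0$. As $p/x\to0$, moving the path across the pole gives $S=T+O(Gx^{-2}|p/x|^{3/2})$, so $x^2S/G\to5/8$. In all cases
\begin{equation}\label{eq:Sbound}
 |S|\lesssim G/|x-p|^2 .
\end{equation}
For large $|p|/x$, this follows by integrating along $|u|=|p|$. For $p$ near $x$, integrate along $|u-x|=|p-x|$.

Under $\PP_p^*$, the ratio $S_t/G_t$ is a local martingale, and its limit at $t_p$ is the variable in \eqref{eq:right}. By Koebe's theorem and \eqref{eq:Sbound}, it is bounded up to the hitting time $t_\eps$ of $B(x,\eps)$. The error in optional stopping is $G^{-1}\EE[S_{t_\eps};t_\eps<\infty]$. Since $\PP(t_\eps<\infty)\to0$, it suffices to bound $S_{t_\eps}$ uniformly.

If $|X-Z|\le|Z|/2$ at that time, then $|S_{t_\eps}|\lesssim N_{t_\eps}$. Otherwise, using $g'(x)\lesssim X/\eps$,
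\[
 |S_{t_\eps}|\lesssim\eps^{-2}\Upsilon^{-2/3}\bigl[\sin(\arg Z)\min(1,X/|Z|)\bigr]^2 .
\]
The segment from the tip to $x$ is mapped to a crosscut from $0$ to $X$. So the bracket is at most a constant times the probability that Brownian motion from $p$ hits this segment before leaving the slit domain. By Beurling's estimate near $p$ and the half-plane estimate near $x$, that probability is $O(\eps\Upsilon^{1/2})$. This gives the required bound.
\end{proof}

\section{Integration by parts in a slit domain}\label{sec:slit}

Let $\sigma$, $D$, $a$, $b$ be as in (M3), and let $\gamma$ be the remaining chordal SLE. We use two measures on systems with a marked point:
\[
 \M_1=\PP(d\gamma)\,\m_\gamma(dp),\qquad
 \M_2=\PP(d\gamma)\,\mu(d\ell)\,\m_\ell(dp).
\]
Under $\M_1$, we put $X=\sigma\cup\gamma$ and let $Y$ be the part of $\gamma$ after $p$. The measure $\M_2$ is restricted to the event that $X=\sigma\cup\gamma\cup\ell$ is a system, and then $Y=\ell$. Put $\varsigma=1$ if $\ell$ is on the right of $\gamma$, and $\varsigma=-1$ if it is on the left. Thus $\varsigma=1$ exactly when $\Omega$ consists of two discs.

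To stay away from $\pa D$, choose $\psi_0:(D;a,b)\to(\D;-1,1)$ conformal and put
\[
 \varpi=\frac{1-|\psi_0|^2}{(\Im\psi_0)^2},\qquad U_s=\{\varpi>s\},\qquad
 \chi_0=\chi\bigl(s_0^{-1}\inf\nolimits_{X\cap D}\varpi\bigr),
\]
where $s_0>0$ is rational. The sets $\psi_0(U_s)$ are ellipses tangent to $\pa\D$ at $\pm1$.

Consider a smooth family $w_p$ of holomorphic vector fields on $U_{s_0/4}$, vanishing for $p$ outside a compact subset of $U_{3s_0}\setminus\{\infty\}$. Assume that in the coordinate $\psi_0$ these fields and their $p$-derivatives are $O(|1-z^2|^{50})$. We call the family \emph{admissible} if
\begin{equation}\label{eq:adm}
 w_p'(p)=3\,\pa_p\bigl[w_p(p)\bigr].
\end{equation}
Integration by parts in $p$ shows that, if $Q$ has a regular pole, then
\begin{equation}\label{eq:res}
 \int\operatorname{Res}_{x=p}\bigl(w_p(x)Q(x,p)\bigr)\,d^2p=0 .
\end{equation}

\begin{proposition}\label{prop:slit}
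Let $c=2^{2/3}c_G/(\pi c_0)$. For almost every $\sigma$, every admissible family, and every $f=\chi_0F(L,A)\m(\phi)$ with $F$ and $\phi$ smooth and compactly supported,
\begin{equation}\label{eq:slit}
 \int\pa_{w_p}^Yf\,d\M_1+ic\int\varsigma\,\pa_{w_p}^Yf\,d\M_2=0 .
\end{equation}
\end{proposition}

The proof occupies the rest of this section. We first apply a M\"obius map $\Phi$ that makes $\sigma\cup U_{s_0/4}$ bounded. Condition \eqref{eq:adm} is preserved if the transported field is multiplied by $|\Phi'(p)|^{-4/3}$, and this factor compensates for the change of $\m(dp)$. We extend $w_p$ to the plane by multiplying it by $\chi(4\varpi/s_0)$. The result is $C^2$ by Koebe distortion and the decay at the endpoints.

We apply Section~\ref{sec:prelim} after integrating over $\sigma$ and over the position of the root, which gives $\mu$ weighted by natural length. Along subsequences, the resulting convergence statements hold for almost every $\sigma$. Auxiliary data are chosen from countable families or handled by Fubini's theorem. Constants may depend on $\sigma$.

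Let $\lambda$ be the branch of $\log(z-p)$ on $U_{s_0/4}\setminus Y$ whose value at $a$ is a fixed smooth function of $p$. Let $\lambda_L$ and $\lambda_R$ be its restrictions to the left and right of $\gamma$, with their boundary values. On $\gamma$ we have $\lambda_R-\lambda_L=2\pi i\ind_Y$. Put $v=-w_p\lambda_L/(2\pi i)$, and let $\M_2^-$ be the restriction of $\M_2$ to $\varsigma=-1$. We begin with the one-sided identity
\begin{equation}\label{eq:onesided}
 \int\pa_vf\,d\M_1-ic\int\pa_{w_p}^\ell f\,d\M_2^-
 =\frac5{12\pi i}\int w_p'(p)f\,d\M_1 .
\end{equation}

\subsection{Avoidance events}

Fix $z_0\in D\setminus\overline{U_{s_0/4}}$ on the left side.

\begin{lemma}\label{lem:avoid}
Let $f=\chi_0\prod_{j\ge1}\chi(\dist(X,K_j)/\delta_j)$, with finitely many finite sets $K_j$. Assume that $\bigcup_jK_j^{\delta_j}$ is connected and contains $z_0$, and that $\bigcup_jK_j^{3\delta_j}$ avoids the support of $p\mapsto w_p$. Then \eqref{eq:onesided} holds.
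\end{lemma}

\begin{proof}
Write each factor as $\chi(t)=\int\ind_{\{t>s\}}\chi'(s)\,ds$. Then $f$ is a mixture of indicators that $X\cap D$ lies in an open set $V$, where $V$ is some $U_s$ with finitely many closed discs removed. We may discard thresholds for which a disc meets $\sigma$. All components of $V$ are simply connected. For almost all thresholds their boundaries are, in the coordinate $\psi_0$, piecewise analytic with convex corners. Let $V_0$ be the component joining $a$ to $b$, and put $Z=\PP(\gamma\subset V_0)$. By conformal restriction \cite{LSWres}, $Z$ is the $5/8$th power of a ratio of boundary Poisson kernels, and $\gamma$ conditioned to stay in $V_0$ is SLE in $V_0$.

We use Hadamard's formula. If $\R$ is pushed into $\HH$ by $uh(x)$, a uniformizing map is $z+\frac u\pi\int h(x)(z-x)^{-1}dx+o(u)$. The mass of configurations that stay in the domain then decreases by $\frac u\pi\int h\,\vartheta\,dx+o(u)$, where:
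\begin{itemize}
\item $\vartheta=5/(8x^2)$ for chordal SLE;
\item $\vartheta=c_GT$ for chordal SLE marked at $p$, by \eqref{eq:decomp} and \eqref{eq:ward};
\item $\vartheta=\frac43\,2^{-2/3}c_0N$ for loops through $p$ with a given orientation, by \eqref{eq:crad}.
\end{itemize}
Thus $\vartheta/\pi$ is the density of the first point of the configuration met by an advancing boundary. The derivative of a minimum, such as $\dist(X,K_j)$, is determined by the velocity at that point. It follows that, for given $p$, the integral of $\pa_vf$ is the mixture over thresholds of $\frac1{2\pi i}\oint_{\pa V}v\vartheta\,dx$. For the part $Y$ alone, we apply this conditionally on the rest of the system. In particular, if $p\in V_0$, then \eqref{eq:right} shows that the density for $Y$ under $\M_1$ on the right boundary is $c_GZS_{V_0}$.

Suppose that $p\in V_0$. Continue $\lambda$ from $a$ along both sides of $\pa V_0$. At a contact with the right side, $v=-w_p\lambda/(2\pi i)+w_p\ind_Y$, and $\M_2^-$ does not contribute. At a contact with the left side, $v=-w_p\lambda/(2\pi i)$. There the loop $\ell$, with its coefficient $-ic$, contributes the density
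\[
 -ic\cdot\tfrac43\,2^{-2/3}c_0\,Z\,\EE_{V_0}[N_\Omega;\,p\in\Omega]=c_GZS_{V_0},
\]
by \eqref{eq:left} and the choice of $c$. The two sides together therefore give
\[
 \frac{c_GZ}{2\pi i}\oint_{\pa V_0}w_p\Bigl(S_{V_0}-\frac{\lambda}{2\pi i}T_{V_0}\Bigr)dx .
\]
The decay of $w_p$ removes the singularities at $a$ and $b$. By Lemma~\ref{lem:pole} and \eqref{eq:res}, the integral of this expression over $p$ is $\frac5{12\pi i}\int w_p'(p)\,c_GZG_{V_0}(p)\,d^2p$. Its mixture is the right side of \eqref{eq:onesided}.

If $p$ lies in another component $V_1$, only $\M_2^-$ contributes. It gives a multiple of $\oint w_pN_{V_1}dx$, which integrates to zero by \eqref{eq:res}.
\end{proof}

\subsection{Area functionals}

For $z\in\C$ put $d(z)=\dist(z,X)\ind_\Omega(z)$. We shall localize admissible families as follows. Let $(\zeta_j)$ be a smooth partition of unity at scale $r$, with $\zeta_j$ supported in $B(p_j,r/2)$, and put
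\begin{equation}\label{eq:local}
 w_p^j(z)=\bigl[\zeta_j(p)+3\,\pa\zeta_j(p)(z-p)\bigr]w_p(z).
\end{equation}
These $O(r^{-2})$ families are admissible and sum to $w_p$. They satisfy $|w_p^j(z)|\lesssim1+|z-p|/r$ and have Lipschitz constant $O(1/r)$.

\begin{lemma}\label{lem:points}
The identity \eqref{eq:onesided} holds for $f=\chi_0\prod_{i=1}^k\chi(d(z_i)/\eps)$, if $\eps$ is small and the discs $B(z_i,3\eps)$ avoid the support of $p\mapsto w_p$.
\end{lemma}

\begin{proof}
Let $r\downarrow0$ dyadically, and put $\delta=r^{11/9}$. Fix $j$ and write $B=B(p_j,r)$. Let $\beta_i$ be the supremum of $\dist(X,\pi)$ over paths $\pi$ from $z_0$ to $z_i$ that avoid $2B$. Put
\[
 f_j=f\prod_i\chi(\beta_i/\delta)=\chi_0\prod_i\chi(\dist(z_i,X)/\eps)\,\chi(\beta_i/\delta).
\]
Replace each supremum by a maximum over finitely many paths in a fine lattice. By inclusion--exclusion, the result is a finite linear combination of the functions in Lemma~\ref{lem:avoid}. Refining the lattice and using Lemma~\ref{lem:mazur}, we obtain \eqref{eq:onesided} for the pair $(w^j,f_j)$. These functions do not depend on $X\cap B$, so the singularity of $\lambda$ and the loops contained in $B$ play no role. It remains to show that the total error from replacing $f_j$ by $f$ tends to zero.

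An error requires $d(z_i)\ge\eps$ and $\beta_i\le2\delta$ for some $i$. For each $b'>\beta_i$, the set $X^{b'}\cup2\overline B$ then contains a closed curve with different winding numbers about $z_0$ and $z_i$. Joining centers of overlapping discs, we may take this curve to consist of arcs of $X$ and of \emph{links} with both ends on $X$. Each link is a path in $3B$, or a segment of length less than $2b'$ that avoids $2B$. As a cycle, the curve is a sum of multiples of the loops of $X$ and of elementary cycles. An elementary cycle contains either one link with both ends on the same loop, or two links joining different loops. One of these cycles separates $z_0$ from $z_i$.

If a small disc separates $z_0$ from $z_i$ in $\Omega$, then $X$ crosses the surrounding annulus four times, out to distance $\eps/C$. Letting $b'\downarrow\beta_i$, we find that one of the following holds. Empty annuli are ignored, and outer radii are capped at $\eps/C$.
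\begin{enumerate}[label=(\alph*)]
\item A segment $[y,y']$ outside $B$, of length at most $2\beta_i$ and with both ends on one loop, together with that loop separates $z_0$ from $z_i$.
\item For some dyadic $s\gtrsim r$, the system crosses both $\An(p_j;4r,s)$ and $\An(p_j;Cs,\eps/C)$ four times.
\item There are points $y_1,y_2$ with the following property, where $t=|y_1-y_2|\vee\delta$ and $s=\diam\ell\gtrsim t$. The system crosses $\An(y_1;C\delta,t/C)$, $\An(y_2;C\delta,t/C)$ and $\An(y_1;Cs,\eps/C)$ four times, and $\An(y_1;Ct,s/C)$ six times.
\end{enumerate}
Case (b) arises when the separating cycle has a link in $3B$. If that link joins different loops, we take $s\asymp r\vee\diam\ell$. Case (c) arises from two segments joining different loops. To see the six crossings, note that both loops cross the annulus in question. If each crossed it only twice, exactly one component of $\Omega\setminus\overline B(y_1,Ct)$ would reach its outer circle. The inner disc would then fail to separate $z_0$ from $z_i$.

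Apply Lemma~\ref{lem:arms}, summing over $j$ and over positions in a grid of mesh $\delta$. Up to factors $r^{-o(1)}$, case (b) has total mass at most $r^{-2}r^{4/3}r^{35/12}=r^{9/4}$. For given dyadic $t\lesssim s$, case (c) has mass at most
\[
 \delta^{-4}t^2\,s^{4/3}(\delta/t)^{35/6}(t/s)^{20/3}s^{35/12}\lesssim\delta^{11/6}.
\]
In these two cases we bound the derivative of $f-f_j$ by $\Nc r^{-1-2\tau}\delta^{-1}$, using \eqref{eq:wind}.

Suppose that (b) and (c) fail for all $i$. In case (a), under $\M_1$, we may take the segment to be a crosscut of $\Omega$, so that $v$ is Lipschitz along it. Under $\M_2^-$, both of its ends move with $w_p^j$, or neither moves. The separating cycle persists under the deformation, and half the length of the deformed segment is an upper bound for $\beta_i$. Hence $|\pa\beta_i|\lesssim\Nc r^{-1-2\tau}\delta$, and the derivative of $f-f_j$ is $O(\Nc r^{-1-2\tau})$. Under $\M_2^-$ it vanishes unless $\diam\ell\gtrsim\eps$. By Lemma~\ref{lem:arms}, the relevant part of case (a) has mass at most $\delta^{-2}\delta^{35/12-o(1)}$.

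The total error, including that on the right side of \eqref{eq:onesided}, is thus at most
\[
 r^{-1-o(1)}\bigl(\delta^{-1}r^{9/4}+\delta^{5/6}+\delta^{11/12}\bigr)
 =r^{-o(1)}\bigl(r^{1/36}+r^{1/54}+r^{13/108}\bigr)\longrightarrow0 .\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:area}
The identity \eqref{eq:slit} holds for $f=\chi_0F(\int_\Omega\phi_1,\dots,\int_\Omega\phi_k)$, where $F$ is smooth and $\phi_i\in C_c^\infty(\C)$.
\end{lemma}

\begin{proof}
We first prove \eqref{eq:onesided}, assuming that the supports of the $\phi_i$ avoid that of $p\mapsto w_p$. Integrating Lemma~\ref{lem:points} over the $z_i$ gives the identity for polynomials in $\int\phi_i\,\chi(d/\eps)$. The derivative of $d(z)$ is determined by the velocity at the point of $X$ nearest to $z$. Under $\M_1$ this velocity is $v(z)+O(\Nc\eps)$ when $d(z)\le2\eps$. Integration by parts in $z$ gives
\[
 \pa_v\int\phi_i\,\chi(d/\eps)=\int\chi(d/\eps)\,\pa(\phi_iv)+O(\Nc|X^{2\eps}|),
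\]
which converges in $L^1$ to $\pa_v\int_\Omega\phi_i=\int_\Omega\pa(\phi_iv)$. Under $\M_2^-$ only loops of diameter bounded below contribute. The same calculation applies with the further error $O(\eps^{-1}|\ell^{C\eps}\cap\gamma^{C\eps}|)$, whose integral is at most $\eps^{23/12-o(1)}$. This proves \eqref{eq:onesided} for polynomial $F$, and then for smooth $F$ by $C^1$ approximation.

For general $\phi_i$, use \eqref{eq:local}, and define $f_j$ by multiplying each $\phi_i$ by $\chi(|z-p_j|/r)$. The identity holds for $(w^j,f_j)$, and $|f-f_j|\lesssim r^2$. The derivative of $f-f_j$ is $O(\Nc r^{1-2\tau})$ under $\M_1$, and $O((r\wedge\diam\ell)^2/r)$ under $\M_2^-$. By (M2), the sum over $j$ of the errors is $O(r^{1/3})$. So \eqref{eq:onesided} holds for $f$.

Apply this to the mirror image and take complex conjugates. We obtain the corresponding identity for the velocity $w_p\lambda_R/(2\pi i)$, with $+ic$ multiplying the loops on the right, and with the opposite sign on the right side. Since $\lambda_R-\lambda_L=2\pi i\ind_Y$, the sum of the two identities is \eqref{eq:slit}.
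\end{proof}

\subsection{Length functionals}

\begin{proof}[Proof of Proposition~\ref{prop:slit}]
Let $\bar\m_\eps$ be the average of $c_1^{-1}\m_{\eps'}$ over $\eps'\in[\eps,2\eps]$ with respect to $d\eps'/\eps'$. It is an integral of quadratic area functionals. By Lemma~\ref{lem:area} and polynomial approximation, \eqref{eq:slit} holds for $\chi_0$ times a smooth function of finitely many $\int_\Omega\phi_i$ and $\bar\m_\eps(\phi_i)$. We claim that
\begin{equation}\label{eq:L1}
 \pa_{w_p}^Y\bar\m_\eps(\phi)\longrightarrow\pa_{w_p}^Y\m(\phi)
\end{equation}
in $L^1(\M_1+\M_2)$, restricted to $X\cap D\subset U_{s_0}$.

Put $\mathcal C=Y^{C\eps}\cap(X\setminus Y)^{C\eps}$. Near $Y$ and off $\mathcal C$, Taylor expansion of $w=w_p$ gives
\[
 \pa_w^Yu_\eps=-w\,\pa u_\eps-\tfrac12w'\eps\pa_\eps u_\eps+O(\eps).
\]
Localize to a neighborhood of $Y$ by a cutoff at scale $\eps$, and integrate by parts. Writing $\m_\eps^Y$ for the localized measure, we get
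\[
 \pa_w^Y\m_\eps(\phi)=\m_\eps^Y\bigl(w\pa\phi+\tfrac23w'\phi\bigr)
 -\tfrac12\eps\pa_\eps\m_\eps^Y(w'\phi)
 +O\bigl(\eps^{1/3}|Y^{C\eps}|+\Nc\eps^{-5/3-2\tau}|\mathcal C|\bigr).
\]
On $\mathcal C$ we have used \eqref{eq:stokes} and \eqref{eq:wind}. After averaging over the scale, the second term is a multiple of $(\m_{2\eps}^Y-\m_\eps^Y)(w'\phi)$. By Lemmas~\ref{lem:LLN} and~\ref{lem:moments}, the first two terms have the required limit. Here loops with $\eps\le\diam\ell\le s$ contribute only $O(s^{2/3})$.

Let $z\in\mathcal C$. Let $s\ge\eps$ be the scale of $\dist(z,\{p,b\})$ under $\M_1$, or of $\diam\ell$ under $\M_2$. Around $z$ there are four crossings from scale $\eps$ to scale $s$, and two from scale $s$ to scale $1$. Moreover, $p$ or the root lies within distance $Cs$ of $z$. By Lemma~\ref{lem:arms}, the integral of $|\mathcal C|$ is at most
\[
 \eps^{-o(1)}\sum_{s\text{ dyadic}}s^{4/3}(\eps/s)^{35/12}s^{2/3}\le\eps^{2-o(1)}.
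\]
Finally, for a loop of diameter $s\le\eps$ the derivative is bounded by
\[
 Cs^2\bigl(\eps^{-2/3}+\eps^{-5/3}\ind_{\{\dist(p,\gamma)\le C\eps\}}\bigr).
\]
By (M2) and the one-point estimate for $\gamma$, this has integral $O(\eps^{1/3})$. This proves \eqref{eq:L1}.

Thus \eqref{eq:slit} holds for $\chi_0$ times any compactly supported smooth function of finitely many $\int_\Omega\phi_i$ and $\m(\phi_i)$. Return to the original coordinates. Approximate $L$ and $A$ using smooth densities that equal $1$ on $B(0,R)$ and are supported in $B(0,3R)$. We take a nonnegative density for $L$, and one of integral zero for $A$. The approximations are exact when $X\subset B(0,R)$. The bounds on their derivatives grow polynomially in $R$, so \eqref{eq:tail} lets us send $R\to\infty$.
\end{proof}

\section{Removing the slit}\label{sec:remove}

We now mark two points. A configuration of the first type is a loop with two points, under $\mu(d\ell)\m(dp)\m(dq)$. Its part $1$ is the arc from $p$ to $q$, and its part $2$ is the other arc. A configuration of the second type is a system $(\ell_1,\ell_2)$ with a point on each loop, under $\mu(d\ell_1)\mu(d\ell_2)\m_{\ell_1}(dp)\m_{\ell_2}(dq)$. Its parts are $\ell_1$ and $\ell_2$. The parts have lengths $L_1$ and $L_2$.

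For a translation invariant function $H$, let $\langle H\rangle_1$ and $\langle H\rangle_2$ be its integrals per unit area over the two types, and put
\[
 \langle H\rangle=\langle H\rangle_1+ic\,\langle\varsigma H\rangle_2 .
\]
Given $k\in C_c^\infty(\C\setminus\{0\})$, define the M\"obius vector field
\begin{equation}\label{eq:field}
 w_{p,q}(z)=k(p-q)+3\,\pa k(p-q)\,\frac{(z-p)(z-q)}{p-q}.
\end{equation}
It satisfies \eqref{eq:adm} both in $p$ and in $q$. Let $\pa^1$ and $\pa^2$ be the derivatives \eqref{eq:der} in which part $1$ or part $2$ moves with this field. Put $\theta=\chi(3L_2/L)$. Thus $\theta=1$ when part $1$ is short, and $\theta=0$ when part $2$ is short.

\begin{proposition}\label{prop:two}
For $f=f(L,A)$ with $f\in C_c^\infty((0,\infty)^2)$,
\begin{equation}\label{eq:two}
 \bigl\langle\pa^1(\theta f)-\pa^2((1-\theta)f)\bigr\rangle=0 .
\end{equation}
\end{proposition}

On the support of $f$, the length is bounded and the area is bounded below. By \eqref{eq:tail}, the diameter has superpolynomial tails. If the two loops are nested, the region between them has area $A$. By \eqref{eq:mom} it therefore contains a disc of radius $1/R$, except on a set of superpolynomially small mass. In applying Lemma~\ref{lem:arms} below, we may thus take $R$ to be an arbitrarily small power of $1/\delta$.

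\begin{proof}
Put $g=f/L$. We first prove
\begin{equation}\label{eq:rooted}
 \langle L_2\,\pa^1g-L_1\,\pa^2g\rangle=0 .
\end{equation}
Choose a root according to natural length and translate it to $0$. In these terms, \eqref{eq:rooted} is the integral of the derivative of $g$ when the part that does not contain the root moves, with the sign $+$ for part $1$ and $-$ for part $2$.

Take the slit of capacity $\rho$ from (M3), on the event $|\psi(a)-\psi(b)|\ge\alpha$. Choose $\psi_0$ with $\psi_0(\infty)\in i\R$, and let $s_0$ be small in terms of $\alpha$. Then $D\setminus U_{3s_0}\subset\{|\psi|>1/2\}\subset B(0,C_1\rho)$ for a constant $C_1$. Put
\[
 h(z)=\Bigl[\Bigl(1-\frac{\psi(z)}{\psi(a)}\Bigr)\Bigl(1-\frac{\psi(z)}{\psi(b)}\Bigr)\Bigr]^{100},\qquad
 e_{p,q}(z)=\frac{p(z-p)(z-q)^2}{z(p-q)^2},
\]
and $\zeta(p)=\chi(|p|/(2C_1\rho))(1-\chi(\rho|p|))$. With $\nu=3\pa\zeta+2\zeta h'/h$, define
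\[
 w^\rho_{p,q}=h\cdot\Bigl[\zeta(p)\zeta(q)w_{p,q}
 +k(p-q)\bigl(\nu(p)\zeta(q)e_{p,q}+\nu(q)\zeta(p)e_{q,p}\bigr)\Bigr].
\]
The field $e_{p,q}$ has a simple zero with derivative $1$ at $p$, and a double zero at $q$. It follows that $w^\rho$ is admissible in each of $p$ and $q$. As $\rho\to0$, it converges to $w_{p,q}$ away from $z=0$. Its cut-off extension is $O(1)$ and has gradient $O(1+|z|^{-1})$, uniformly in $\rho$, up to polynomial factors in $1+|z|+|p|+|q|$.

Expand $w^\rho_{p,q}=\sum_j\phi_j(q)w_p^j$ in a localized Fourier series in $q$. Apply Proposition~\ref{prop:slit} to $w^j$ and $\chi_0\,g\,\m(\phi_j)$, and sum over $j$. The terms in which $\m(\phi_j)$ is differentiated sum to zero, because
\begin{equation}\label{eq:divfree}
 \bigl[\pa_qw^\rho_{p,q}(z)+\tfrac23\pa_zw^\rho_{p,q}(z)\bigr]_{z=q}=0
\end{equation}
by admissibility in $q$. Subtract the identity obtained by exchanging the roles of $p$ and $q$. For one loop, the motion after the later marked point cancels. For two loops, the terms with both points on $\ell$ cancel. What remains is the rooted form of \eqref{eq:rooted}, with $w^\rho$ and $\chi_0g$ in place of $w$ and $g$. Integrate it over $\sigma$.

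The derivative of $\chi_0$ is $O(1/\rho)$, and vanishes unless the moving part meets $B(0,C_1\rho)$. If it does, and $\min(|p|,|q|)\asymp s\ge\rho$, then there are four crossings from scale $\rho$ to scale $s$, and two from scale $s$ to scale $1$. Average the root over $B(0,\rho)$ and apply Lemma~\ref{lem:arms}. This term is at most
\[
 \rho^{-1-o(1)}\sum_{s\text{ dyadic}}\rho^{-2/3}(\rho/s)^{35/12}s^{2/3}s^{4/3}\le\rho^{1/3-o(1)}.
\]
The derivative of $g$ converges in $L^1$ by dominated convergence. For the area we use \eqref{eq:stokes} and \eqref{eq:wind}. For the length we use \eqref{eq:mom}, which makes $\int|z|^{-1}d\m$ integrable and also controls small loops.

It remains to remove $\chi_0$ and the restriction on $\psi(a),\psi(b)$. Fix $t>0$. By (M3) and the one-point estimate,
\[
 \mu_0\bigl(\diam\ell>t,\ |\psi(a)-\psi(b)|<\alpha\bigr)\longrightarrow0
\]
as $\alpha\to0$, uniformly in small $\rho$. A loop of diameter greater than $t$ has $\psi(\gamma)$ passing within distance $C\rho/t$ of $0$. By restriction and the existence of the Green's function \cite{LR}, the probability that $\gamma$ does so and leaves $U_{2s_0}$ is
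\[
 C(\rho/t)^{2/3}\bigl[G_\D(0)-\PP(\gamma\subset U_{2s_0})\,G_{\psi(U_{2s_0})}(0)+o(1)\bigr].
\]
The bracket tends to zero as $\rho\to0$ and then $s_0\to0$. Letting $\rho$, $s_0$ and $\alpha$ tend to zero in this order proves \eqref{eq:rooted}.

Finally, put $H=(L_2-\theta L)g$, which is $O(L_1L_2)$. M\"obius flows preserve $\mu$, and \eqref{eq:divfree} holds for $w_{p,q}$ at both marked points. Hence $\langle(\pa^1+\pa^2)H\rangle=0$. To obtain this per unit area, insert a smooth compactly supported function of $q$; the term containing its derivative vanishes by translation invariance. Subtracting this identity from \eqref{eq:rooted} gives \eqref{eq:two}.
\end{proof}

\section{Proofs of the main results}\label{sec:proofs}

\begin{proof}[Proof of Theorem~\ref{thm:loop}]
Apply Proposition~\ref{prop:two} with
\[
 k(x)=\frac{\chi(|x|/r)-\chi(|x|/R)}{\bar x},\qquad x=p-q,
\]
and let $r\to0$ and $R\to\infty$. There are three contributions.

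\emph{Translation.} The constant term of \eqref{eq:field} changes no length, and does not change the area of a pair of loops. For a single loop it gives $\pa^1A=-\pa^2A=-\frac i2k(x)\bar x$. Its contribution therefore tends to
\begin{equation}\label{eq:c1}
 -\frac i2\int L\,\pa_Af\,dn .
\end{equation}

\emph{The region $|x|\asymp r$.} Here $|\pa k|\lesssim r^{-2}$. A separate loop of diameter at most $r$ gives a derivative $O(r^{-2}(L(\ell)+|A(\ell)|))$. By \eqref{eq:mom}, such loops contribute $O(r^{2/3})$ in total.

Otherwise let $s\gtrsim r$ be the smaller of the diameters of the two parts. Outside a set of superpolynomially small mass, the corresponding part has length at most $r^{-\tau}s^{4/3}$. It is then the only part that is differentiated, unless $s\gtrsim r^{\tau}$. On a disc of radius $Cs$ about $p$, the field $(z-p)(z-q)/x$ has derivative $O(s/r)$. By \eqref{eq:der}, \eqref{eq:stokes} and \eqref{eq:wind}, the integrand is at most $\Nc r^{-3-C\tau}s^{7/3}$. Around $p$ there are four crossings from scale $r$ to scale $s$, and two from scale $s$ to scale $1$. By Lemma~\ref{lem:arms}, the mass per unit area is at most $r^{-2-o(1)}r^{8/3}(r/s)^{35/12}s^{2/3}$. Summing over dyadic $s$ gives a contribution of at most $r^{7/12-o(1)}$. So this region contributes nothing in the limit.

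\emph{The region $|x|\asymp R$.} Here $\int\pa k\,d^2x=-\pi$. By \eqref{eq:tail}, only pairs of loops much smaller than $R$ contribute in the limit. They are disjoint and not nested. Since $A>0$, both are counterclockwise, so $\varsigma=1$ and their measure is $n\otimes n$. The field $(z-p)(z-q)/x$ is asymptotic to $z-p$ on the first loop and to $-(z-q)$ on the second. Put $\mathcal D_j=\frac23L_j\pa_{L_j}+A_j\pa_{A_j}$. By dominated convergence, the contribution tends to
\begin{equation}\label{eq:c2}
 -3\pi ic\iint\bigl[\mathcal D_1(\theta f)+\mathcal D_2((1-\theta)f)\bigr]\,dn\,dn,
\end{equation}
where $f$ is evaluated at $(L_1+L_2,A_1+A_2)$.

Integration by parts against $t^{-3/2}dt$, at fixed $A/L^{3/2}$, gives $3\int\mathcal Dh\,dn=\int(h-h(0,0))\,dn$. The function $\theta f$ equals $f(L_2,A_2)$ when $L_1=A_1=0$, and symmetrically for $(1-\theta)f$. Hence \eqref{eq:c2} is $-\pi ic$ times the left side of \eqref{eq:loop}. Since \eqref{eq:c1} and \eqref{eq:c2} sum to zero, the theorem follows.
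\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $m_k$ be the $k$th conditional moment of $A/L^{3/2}$. It is finite by \eqref{eq:tail}. For $k\ge1$ and $h\in C_c^\infty(0,\infty)$, equation \eqref{eq:loop} extends to $f=A^kh(L)$ by dominated convergence, since cutting off near $A=0$ preserves a uniform local Lipschitz bound. We have $\int A^jh(L)\,dn=a_0m_j\int h(t)t^{3(j-1)/2}dt$. Put
\[
 J_j=\frac{m_j}{j!}\,\Gamma\Bigl(\frac{3j-1}2\Bigr),\qquad\text{so that }J_0=-2\sqrt\pi .
\]
Expand $(A_1+A_2)^k$ and evaluate the beta integrals. The subtracted terms in \eqref{eq:loop} give the analytic continuation of these integrals at $j=0$ and $j=k$. Both sides are multiples of $\int h(t)t^{3k/2-2}dt$, and we obtain
\[
 \sum_{j=0}^kJ_jJ_{k-j}+\frac{3k-4}{4\pi ca_0}J_{k-1}=0 .
\]
Write $J_k=4\sqrt\pi\,(4\pi^{3/2}ca_0)^{-k}K_k$. Then $K_0=-1/2$ and
\[
 K_k=\frac{3k-4}4K_{k-1}+\sum_{j=1}^{k-1}K_jK_{k-j}.
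\]
This is Tak\'acs' recursion. Its solution satisfies
\[
 \EE\mathcal B^k=\frac{4\sqrt\pi\,2^{-k/2}k!}{\Gamma((3k-1)/2)}K_k,
\]
and these moments determine the law of $\mathcal B$; see \cite{Takacs,Janson}. Therefore $m_k=\mathfrak a^k\EE\mathcal B^k$ for all $k$, with $\mathfrak a=((2\pi)^{3/2}ca_0)^{-1}$. This proves the theorem.
\end{proof}

\begin{proof}[Proof of Corollaries~\ref{cor:scaling} and~\ref{cor:BM}]
The first corollary follows from Theorem~\ref{thm:main} and the classical formula (see \cite{Janson})
\[
 \int_0^\infty\bigl(1-\EE e^{-st-gt^{3/2}\mathcal B}\bigr)\frac{dt}{\sqrt{2\pi t^3}}
 =-(2g)^{1/3}\frac{\Ai'}{\Ai}(2^{1/3}sg^{-2/3}).
\]

Per unit area, the Brownian loop measure is the mixture of bridges of duration $t$ with density $1/(2\pi t^2)$. The outer boundary of such a bridge has length $t^{2/3}L$ and area $tA$. The integral of $h(\text{area}/\text{length}^{3/2})$ over loops whose outer boundary has length greater than $1$ is therefore $\frac1{2\pi}\EE[L^{3/2}h(A/L^{3/2})]$. By (M1) and Theorem~\ref{thm:main}, this is a finite constant times $\EE h(\mathfrak a\mathcal B)$. The last identity follows from $\EE A=\pi/5$ \cite{GT}, $\EE\mathcal B=\sqrt{\pi/8}$ and $\EE\mathcal B^2=5/12$.
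\end{proof}

\begin{remark}
The constant in \eqref{eq:loop} admits an independent check. By \cite{Werner}, the mass of unoriented loops that surround a point, stay in $V'$ and leave $V$ is $c_2\log(\crad_{V'}/\crad_V)$ for a constant $c_2$. Scaling then shows that the case $k=1$ above is equivalent to $6\pi cc_2=1$. For loops touching $\R$ at a given point, the ratio of the mass passing through $p$ to the mass surrounding $p$ is $\frac23(c_0/c_2)(2\Im p)^{-2/3}$, by \eqref{eq:crad}. Computed from $G$ and Schramm's left-passage formula, the same ratio is $4c_G(\Im p)^{-2/3}$. Thus $c_0=6\cdot2^{2/3}c_Gc_2$, which agrees with the value of $c$ in Proposition~\ref{prop:slit}.
\end{remark}

\end{document}
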